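\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}

\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{On Ehrhard's inequality for Cauchy measures and the analogue of the heat flow in the Brunn-Minkowski theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Costa and Cover proposed the outer parallel sets as the geometric counterpart of the heat flow, and Fradelizi and Marsiglietti showed that their volume lacks the expected concavity. We use instead the convolution with Cauchy measures. Our main result is that Ehrhard's inequality, in the general form due to Borell, holds for all Borel sets and for every measure with density proportional to $(1+|x|^2)^{-(n+\nu)/2}$ on $\R^n$, $\nu>0$. This inequality contains the Brunn-Minkowski inequality and the Gaussian Ehrhard-Borell inequality as limit cases. For $n\ge3$, the same flow gives a monotone and convex path from the surface area of any smooth bounded set to that of the ball of equal volume.
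\end{abstract}

\section{Introduction}

We begin with the analogy from which our question comes. Let $N$ denote the entropy power and $I$ the Fisher information. Costa and Cover \cite{CC} compared the inequalities
$$
N(X+Y)\ge N(X)+N(Y)\quad\mbox{and}\quad |A+B|^\frac1n\ge|A|^\frac1n+|B|^\frac1n,
$$
where $X,Y$ are independent random vectors and $A,B$ are non-empty compact sets in $\R^n$. On the side of Information theory, the heat flow $X_t=X+\sqrt t\,G$, with $G$ a standard Gaussian vector, does two things. It proves the entropy power inequality, by the argument of Stam \cite{St}. It also gives a monotone path to the isoperimetric inequality for entropy: Costa's theorem \cite{C} on the concavity of $t\mapsto N(X_t)$ says that $N(X_t)I(X_t)$ is non-increasing.

For sets, Costa and Cover suggested the flow $A+tB_2^n$ and conjectured that $t\mapsto|A+tB_2^n|^{1/n}$ is concave, so that the isoperimetric ratio would decrease to that of the ball. Fradelizi and Marsiglietti \cite{FM} proved this on the line and for connected planar sets, but they showed that it fails in general, even for star-shaped sets when $n\ge3$. Other direct transcriptions of entropy inequalities have failed too: the one of the Blachman-Stam inequality \cite{DCT,FGM}, the one of the monotonicity of entropy \cite{FMMZ} and, recently, Courtade's conjecture \cite{FH}. One may thus ask whether some other flow does for sets what the heat flow does for random vectors.

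For the standard Gaussian measure $\gamma_n$, the heat flow itself proves a very strong inequality of Brunn-Minkowski type. We write $\Phi_\infty$ for the distribution function of $\gamma_1$.

\begin{theo}[Ehrhard \cite{E}, Borell \cite{B03,B08}]\label{gauss}
Let $\alpha,\beta>0$ satisfy $|\alpha-\beta|\le1\le\alpha+\beta$. For all Borel sets $A,B\subset\R^n$ of positive measure,
$$
\Phi_\infty^{-1}(\gamma_n(\alpha A+\beta B))\ge\alpha\,\Phi_\infty^{-1}(\gamma_n(A))+\beta\,\Phi_\infty^{-1}(\gamma_n(B)).
$$
\end{theo}

Ehrhard treated convex sets with $\alpha+\beta=1$, Lata{\l}a \cite{L} allowed one of the sets to be arbitrary, and Borell obtained the general statement. Other proofs are given in \cite{BH,vH,I} and the equality cases in \cite{SvH}. This inequality has been regarded as a Gaussian phenomenon. For instance, Ivanisvili \cite{I} showed that its functional form characterizes the Gaussian measures among the even measures on the line with smooth positive density and finite moments. We know of no earlier non-Gaussian measure in dimension $n\ge2$ which was shown to satisfy it with its own distribution function.

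In this paper, we show that a whole family of measures does, and that the convolution with these measures plays both roles of the heat flow. For $\nu>0$, the \textit{Cauchy measure} (or Student distribution) $\mu_{n,\nu}$ is the probability measure on $\R^n$ given by
$$
\de\mu_{n,\nu}(x)=\frac{c_{n,\nu}\,\de x}{(1+|x|^2)^{\frac{n+\nu}{2}}}.
$$
Its one-dimensional marginals are equal to $\mu_{1,\nu}$, whose distribution function we denote by $\Phi_\nu$. The following theorem is our main result.

\begin{theo}\label{main}
Let $n\ge1$, $\nu>0$ and $\mu=\mu_{n,\nu}$. Let $\alpha,\beta>0$ satisfy $|\alpha-\beta|\le1\le\alpha+\beta$, and let $A,B\subset\R^n$ be Borel sets of positive measure.
\begin{enumerate}
\item One has
\begin{equation}\label{ehrhard}
\Phi_\nu^{-1}(\mu(\alpha A+\beta B))\ge\alpha\,\Phi_\nu^{-1}(\mu(A))+\beta\,\Phi_\nu^{-1}(\mu(B)),
\end{equation}
with equality for half-spaces having the same outer normal.
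\item If the two sides of (\ref{ehrhard}) are finite and equal, then $A$ and $B$ are such half-spaces up to null sets, except possibly when $\alpha+\beta=1$ and $\mu(A)=\mu(B)$, or when $|\alpha-\beta|=1$ and $\mu(A)+\mu(B)=1$.
\end{enumerate}
\end{theo}

For arbitrary sets, the best inequality previously known to us for $\mu_{n,\nu}$ is Borell's $(-\frac1\nu)$-concavity \cite{B75}. Improvements for symmetric convex sets are proved in \cite{CR}, and one-dimensional inequalities of Gaussian type are studied in \cite{BZ}. Inequality (\ref{ehrhard}) implies the $(-\frac1\nu)$-concavity and is sharp for all values of $\mu(A)$ and $\mu(B)$. It gives the Brunn-Minkowski inequality for small sets and Theorem~\ref{gauss} as $\nu\to+\infty$. Heavy tails cannot be avoided: we show in Theorem~\ref{light} that, for $n\ge2$, a continuous and rapidly decreasing radial density satisfies Ehrhard's inequality only if it is Gaussian.

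When $\nu=n$, the convolution with the dilates of $\mu_{n,\nu}$ also provides the monotone path that the parallel sets fail to give.

\begin{theo}\label{path}
Let $n\ge3$ and let $A\subset\R^n$ be a bounded measurable set with $|A|>0$. For $h>0$, define
$$
P_A(h)=\frac1{\kappa_nh}\int_{\R^n}\left(1+\Phi_n^{-1}\Big(\mu_{n,n}\Big(\frac{A-x}{h}\Big)\Big)^2\right)^{-\frac{n-1}2}\de x,
$$
where $\kappa_n=\int_\R(1+s^2)^{-\frac{n-1}2}\de s$.
\begin{enumerate}
\item The function $P_A$ is non-increasing, and it is a convex function of $h^{n-2}$. It is constant if $A$ is a ball up to a null set, and strictly decreasing otherwise.
\item As $h\to+\infty$, $P_A(h)$ tends to $n|B_2^n|^\frac1n|A|^\frac{n-1}n$.
\item If $A$ is an open set with $C^2$ boundary, then $P_A(h)$ tends to the surface area $|\partial A|$ as $h\to0$.
\end{enumerate}
\end{theo}

Let us say where our tools come from. The idea of letting three sets evolve by a partial differential equation and of applying a maximum principle is Borell's \cite{B03}. Our equation is elliptic, so the argument is also close to the concavity maximum principles of Korevaar \cite{Ko} and Kennington \cite{Ke}. The equation itself is classical, see \cite{CS}, and Bakry, Gentil and Scheffer \cite{BGS} used it to prove Beckner inequalities for Cauchy measures. The new step is Proposition~\ref{contact}. Each set has its own scale, the three scales range over the side lengths of all triangles, and the equations are combined with weights which depend on the solutions. For Theorem~\ref{path}, we borrow from Bakry and Ledoux \cite{BL} the idea of composing a flow with an isoperimetric profile.

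Section 2 introduces the flow and relates (\ref{ehrhard}) to classical inequalities. Section 3 contains the proof of Theorem~\ref{main}, some consequences for convex sets and the result on light tails. Theorem~\ref{path} is proved in Section 4.

\section{Properties of the Cauchy flow and links with geometric inequalities}

The symbol $|\cdot|$ stands for both the Euclidean norm and the Lebesgue measure, $B_2^n$ is the closed unit ball, $A^c$ is the complement of $A$ and $d(x,A)$ is the distance from $x$ to $A$. The Minkowski sum of two Borel sets is analytic, hence Lebesgue measurable. We fix $n$ and $\nu$ and write $\mu=\mu_{n,\nu}$, $\Phi=\Phi_\nu$, with the conventions $\Phi^{-1}(1)=+\infty$ and $\Phi^{-1}(s)=-\infty$ for $s\le0$. We shall use that
\begin{equation}\label{Phi}
\Phi^{-1}(1-s)=-\Phi^{-1}(s),\qquad \frac{\Phi''(u)}{\Phi'(u)}=-\frac{(\nu+1)u}{1+u^2},\qquad \Phi^{-1}(s)\underset{s\to0}{\sim}-c_\nu s^{-\frac1\nu},
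\end{equation}
for some $c_\nu>0$. For a measurable set $A$, a point $x\in\R^n$ and $h>0$, we set
$$
\om_A(x,h)=\mu\Big(\frac{A-x}h\Big)=\int_A\frac{c_{n,\nu}\,h^\nu\,\de y}{(h^2+|x-y|^2)^\frac{n+\nu}2},\qquad W_A(x,h)=h\,\Phi^{-1}(\om_A(x,h)).
$$
We call $\om_A$ the \textit{Cauchy flow} of $A$. As $h\to0$, it tends almost everywhere to the indicator function of $A$. If $A$ is a half-space, then $W_A(x,h)$ is the signed distance from $x$ to $\partial A$, for every $h$. In general, $W_A$ increases with $A$ and, for $\la>0$,
\begin{equation}\label{sym}
W_{\la A}(\la x,\la h)=\la W_A(x,h),\qquad W_{-A}(-x,h)=W_A(x,h),\qquad W_{A^c}=-W_A.
\end{equation}

\subsection{Properties of the Cauchy flow}

The operators $\nabla$ and $\Delta$ act on the $n+1$ variables $(x,h)$, unless a subscript says otherwise. We define
$$
Lf=\Delta f-\frac{\nu-1}h\,\partial_hf,\qquad R(w)=w\,(|\nabla w|^2-1)+\Big(h-\frac{w^2}h\Big)\partial_hw.
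$$

\begin{prop}\label{pde}
For every measurable set $A$, the function $\om_A$ is real analytic and $L\om_A=0$. Moreover, if $f(x,h)$ is a smooth function with values in $(0,1)$ and $w=h\,\Phi^{-1}(f)$, then
\begin{equation}\label{eqw}
(h^2+w^2)\Delta w-(\nu+1)R(w)=\frac{h\,(h^2+w^2)}{\Phi'(w/h)}\,Lf.
\end{equation}
\end{prop}

\begin{proof}
For a smooth function $v$ one has $L(h^\nu v)=h^\nu(\Delta v+\frac{\nu+1}h\partial_hv)$. If $v$ depends only on $r=(h^2+|x-y|^2)^{1/2}$, the last bracket is $v''+\frac{n+\nu+1}rv'$, which vanishes for $v=r^{-n-\nu}$. Differentiation under the integral gives $L\om_A=0$. The analyticity follows, since $L$ is elliptic with analytic coefficients on $\{h>0\}$.

Now let $u=w/h=\Phi^{-1}(f)$. By (\ref{Phi}),
\begin{equation}\label{equ}
\frac{Lf}{\Phi'(u)}=Lu-\frac{(\nu+1)u}{1+u^2}\,|\nabla u|^2.
\end{equation}
From $w=hu$ we get
$$
h^2Lu=h\Delta w-(\nu+1)(\partial_hw-u),\qquad h^2|\nabla u|^2=|\nabla w|^2-2u\,\partial_hw+u^2.
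$$
Therefore
$$
\frac{h^2Lf}{\Phi'(u)}=h\Delta w-(\nu+1)\,\frac{u\,(|\nabla w|^2-1)+(1-u^2)\,\partial_hw}{1+u^2}.
$$
Multiplying by $h(1+u^2)$, we obtain (\ref{eqw}).
\end{proof}

For $\nu=n$, the balls have an explicit flow, as the Gaussian vectors have under the heat flow. The next proposition is not needed for Theorem~\ref{main}. Its second part is a form of the Schwarz lemma for hyperbolic harmonic functions, see \cite{Bu}.

\begin{prop}\label{balls}
Let $\nu=n$.
\begin{enumerate}
\item For $r>0$ one has $\displaystyle W_{rB_2^n}(x,h)=\frac{r^2-|x|^2-h^2}{2r}$.
\item Let $0<\mu(A)<1$ and $u=\Phi^{-1}(\om_A)$. Then $h^2|\nabla u|^2\le1+u^2$. Equality holds everywhere if, up to a null set, $A$ is a ball, a half-space or the complement of a ball. Otherwise it holds nowhere.
\end{enumerate}
\end{prop}

\begin{proof}
The inverse stereographic projection
$$
\theta(y)=(\theta',\theta_0)=\frac{(2y,|y|^2-1)}{1+|y|^2}
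$$
sends $\mu$ to the uniform probability measure $\sigma$ on the sphere $S^n$. The sets which it sends to caps are the balls, the half-spaces and the complements of balls. The half-space $\{y_1\le s\}$ corresponds to $\{\theta_1+s\theta_0\le s\}$. Hence, for every unit vector $e$, the cap $\{\langle\theta,e\rangle\le s/\sqrt{1+s^2}\}$ has measure $\Phi(s)$.

Set $b=\frac12(r^2-|x|^2-h^2)$. The ball $\{y;|x+hy|\le r\}$ corresponds to the cap $\{h\langle x,\theta'\rangle+(b+h^2)\theta_0\le b\}$, and $h^2|x|^2+(b+h^2)^2=b^2+r^2h^2$. Its measure is thus $\Phi(b/(rh))$, which proves the first part.

For the second part, we may assume that $(x,h)=(0,1)$, by translating and dilating $A$. Differentiating the kernel, we find
$$
\nabla\om_A(0,1)=n\int_{\theta(A)}\theta\,\de\sigma(\theta).
$$
Among the subsets of $S^n$ of a given measure, the integral of $\langle\theta,e\rangle$ is maximal for the cap centered at $e$ and, up to null sets, only for it. Hence, for a given $\mu(A)=\Phi(s)$, the value $|\nabla u(0,1)|$ is maximal exactly when $\theta(A)$ is a cap. This maximum may be computed on $\{y_1\le s\}$, for which $u=(s-x_1)/h$ and $|\nabla u(0,1)|^2=1+s^2$.
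\end{proof}

\subsection{Links with geometric inequalities}

Inequality (\ref{ehrhard}) says that $W$ is superadditive. It also has a form in which the three sets play the same role, and this is the form we shall prove.

\begin{prop}\label{equiv}
Let $h_1,h_2,h_3>0$. The following statements are equivalent.\\
(i) Inequality (\ref{ehrhard}) holds with $\alpha=h_1/h_3$ and $\beta=h_2/h_3$, for all Borel sets of positive measure.\\
(ii) For all Borel sets $A,B$ of positive measure and all $x,y\in\R^n$,
$$
W_{A+B}(x+y,h_3)\ge W_A(x,h_1)+W_B(y,h_2).
$$
(iii) For all measurable sets $A_1,A_2,A_3$ of positive measure such that $0\notin A_1+A_2+A_3$, and all points such that $x_1+x_2+x_3=0$,
$$
W_{A_1}(x_1,h_1)+W_{A_2}(x_2,h_2)+W_{A_3}(x_3,h_3)\le0.
$$
(iv) Statement (iii) holds for compact sets.
\end{prop}

\begin{proof}
Statement (ii) is (i) written for the sets $(A-x)/h_1$ and $(B-y)/h_2$. Statements (iii) and (iv) are equivalent by inner regularity. The condition $0\notin A_1+A_2+A_3$ means that $A_3\subset-(A_1+A_2)^c$, so (ii) implies (iv) by (\ref{sym}). Finally, assume (iii). If $(A+B)^c$ is a null set, the left-hand side of (ii) is $+\infty$. Otherwise we apply (iii) to $A$, $B$ and $-(A+B)^c$.
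\end{proof}

\noindent
{\bf Remarks.} Let us see what Theorem~\ref{main} contains.
\begin{enumerate}
\item Let $A,B$ be compact sets of positive measure. By (\ref{Phi}), for some $c>0$ depending only on $n$ and $\nu$,
\begin{equation}\label{large}
W_A(0,h)\sim-c\,h^{1+\frac n\nu}|A|^{-\frac1\nu}\qquad(h\to+\infty).
\end{equation}
Apply (ii) with $x=y=0$, $h_1=t|A|^{1/n}$, $h_2=t|B|^{1/n}$, $h_3=h_1+h_2$, and let $t\to+\infty$. The result is $|A+B|\ge(|A|^{1/n}+|B|^{1/n})^n$, the Brunn-Minkowski inequality.
\item As $\nu\to+\infty$, the image of $\mu_{n,\nu}$ by $x\mapsto\sqrt\nu\,x$ tends to $\gamma_n$ in total variation, and $\sqrt\nu\,\Phi_\nu^{-1}$ tends to $\Phi_\infty^{-1}$ locally uniformly on $(0,1)$. Hence (\ref{ehrhard}) implies Theorem~\ref{gauss}.
\item The function $\Phi^{-1/\nu}$ is decreasing and convex, by the one-dimensional case of \cite{B75}. Applying it to (\ref{ehrhard}) with $\alpha+\beta=1$, we recover
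$$
\mu(\alpha A+\beta B)^{-\frac1\nu}\le\alpha\,\mu(A)^{-\frac1\nu}+\beta\,\mu(B)^{-\frac1\nu}.
$$
\item The conditions on $\alpha$ and $\beta$ are necessary. Indeed, apply (ii) to $A=\eps h_1B_2^n$ and $B=\eps h_2B_2^n$, with $x=y=0$, and let $\eps\to0$. By (\ref{sym}) and (\ref{large}), we get $h_3\le h_1+h_2$. The two other triangle inequalities follow from the symmetry of (iii).
\item For $\nu=n$, statement (ii) and Proposition~\ref{balls} give a local estimate for the parallel sets of any Borel set $A$ of positive measure: for $t>0$ and $h\ne h'$,
$$
W_{A+tB_2^n}(x,h)\ge W_A(x',h')+\frac t2-\frac{|x-x'|^2+(h-h')^2}{2t}.
$$
There is equality for $A=rB_2^n$ and $(x',h')=\frac r{r+t}(x,h)$.
\end{enumerate}

\section{Ehrhard's inequality for Cauchy measures}

We denote by $\D$ the set of all $z=(x_i,h_i)_{i=1,2,3}$ such that
$$
x_1+x_2+x_3=0,\qquad h_i>0,\qquad 2\max_ih_i\le h_1+h_2+h_3.
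$$
The last condition means that the $h_i$ are the side lengths of a possibly flat triangle. Equivalently, there are $\eta_1,\eta_2,\eta_3\in\R^2$ with
\begin{equation}\label{eta}
|\eta_i|=h_i,\qquad\eta_1+\eta_2+\eta_3=0.
\end{equation}
Since the $h_i$ are positive, at most one triangle inequality can be an equality. A function with index $i$, and its derivatives, will always be evaluated at $(x_i,h_i)$.

\subsection{The inequality}

We first examine a point where the inequality would be on the verge of failing.

\begin{prop}\label{contact}
Let $z\in\D$ and let $w_i$ be smooth near $(x_i,h_i)$. Assume that $S=w_1+w_2+w_3$ vanishes at $z$ and is non-positive on a neighbourhood of $z$ in $\D$. Then, at $z$,
\begin{equation}\label{two}
\sum_{i=1}^3(h_i^2+w_i^2)\Delta w_i\le0\le\sum_{i=1}^3R(w_i).
\end{equation}
Moreover the three vectors $\nabla_xw_i$ are equal. If the triangle is not flat, then $\partial_hw_i=0$ for all $i$. If $h_3=h_1+h_2$, then $\partial_hw_3=-\partial_hw_1=-\partial_hw_2=q$ for some $q\ge0$, and
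\begin{equation}\label{square}
\sum_{i=1}^3R(w_i)=q\,\frac{h_1h_2}{h_3}\Big(\frac{w_1}{h_1}-\frac{w_2}{h_2}\Big)^2.
\end{equation}
\end{prop}

\begin{proof}
We number the indices so that $h_3$ is the largest side. Let $a\in\R^3$ satisfy $a_1+a_2+a_3=0$, and let $e_j$ be a vector of the canonical basis of $\R^n$. For small $s$ of either sign, both variations
\begin{equation}\label{var}
(x_i)_i\longrightarrow(x_i+sa_ie_j)_i,\qquad(h_1,h_2,h_3)\longrightarrow(h_1+sa_1,h_2+sa_2,h_3-sa_3)
\end{equation}
stay in $\D$, the second one because it does not change $h_1+h_2-h_3$. Along each of them, the second derivative of $S$ is non-positive at $s=0$. Adding these $n+1$ inequalities, we get
\begin{equation}\label{stam}
a_1^2\,\Delta w_1+a_2^2\,\Delta w_2+a_3^2\,\Delta w_3\le0.
\end{equation}
We use (\ref{stam}) three times: with the first coordinates of the vectors $\eta_i$ of (\ref{eta}), with their second coordinates, and with $a_i=w_i$, which is allowed since $S(z)=0$. The sum of the three inequalities is the first half of (\ref{two}).

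The first derivatives of $S$ along (\ref{var}) vanish. Hence the $\nabla_xw_i$ are equal and $\partial_hw_1=\partial_hw_2=-q$, where $q=\partial_hw_3$. We may decrease $h_3$ alone without leaving $\D$, so $q\ge0$. If the triangle is not flat, we may also increase it, so $q=0$. In all cases $|\nabla w_i|$ does not depend on $i$, and therefore
$$
\sum_{i=1}^3w_i\,(|\nabla w_i|^2-1)=(|\nabla w_1|^2-1)\,S(z)=0.
$$
It follows that
$$
\sum_{i=1}^3R(w_i)=q\,\Big(h_3-h_1-h_2+\frac{w_1^2}{h_1}+\frac{w_2^2}{h_2}-\frac{(w_1+w_2)^2}{h_3}\Big).
$$
This is zero if the triangle is not flat, and it reduces to (\ref{square}) if $h_3=h_1+h_2$.
\end{proof}

\noindent
{\bf Remark.}
The Blachman-Stam inequality can be written as $(a_1+a_2)^2I(X+Y)\le a_1^2I(X)+a_2^2I(Y)$. Inequality (\ref{stam}) has the same form, with $-\Delta W$ in place of the Fisher information, but it is needed only at a point of contact.\\

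By Proposition~\ref{equiv}, the first part of Theorem~\ref{main} amounts to the following statement, the equality for half-spaces being clear.

\begin{theo}\label{three}
Let $A_1,A_2,A_3\subset\R^n$ be compact sets of positive measure with $0\notin A_1+A_2+A_3$. Then $W_{A_1}+W_{A_2}+W_{A_3}\le0$ on $\D$.
\end{theo}

\begin{proof}
For $\eps\ge0$, we set
$$
f_i^\eps=\om_{A_i}-\eps\,(1+h^{\nu/2}),\qquad w_i^\eps=h\,\Phi^{-1}(f_i^\eps),\qquad S_\eps(z)=\sum_{i=1}^3w_i^\eps(x_i,h_i).
$$
Since $\om_{A_i}<1$, the map $(\eps,z)\mapsto S_\eps(z)$ is continuous from $\R_+\times\D$ to $[-\infty,+\infty)$. From $Lh^a=a(a-\nu)h^{a-2}$ we get
\begin{equation}\label{strict}
Lf_i^\eps=\frac{\eps\nu^2}4\,h^{\frac\nu2-2}>0\qquad(\eps>0).
\end{equation}
Assume that $S_0$ is positive somewhere. Then, for some $\eps_0\in(0,1)$, the set
$$
E=\{(\eps,z)\in[\eps_0,+\infty)\times\D;\ S_\eps(z)\ge0\}
$$
is not empty.

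Let us show that $E$ is compact. On $E$ the three numbers $f_i^\eps$ are positive, so $\eps\le1$ and
\begin{equation}\label{bound}
\eps_0\le\om_{A_i}(x_i,h_i)\le\frac{c_{n,\nu}\,|A_i|\,h_i^\nu}{(h_i^2+d(x_i,A_i)^2)^\frac{n+\nu}2}.
\end{equation}
The right-hand side is at most $c_{n,\nu}|A_i|(h_i^2+d(x_i,A_i)^2)^{-n/2}$, so $E$ is bounded. Let $(\eps,z)$ be the limit of a sequence of points of $E$. By continuity, it is enough to check that the three limits $h_i$ are positive. By (\ref{bound}), $h_i=0$ implies $x_i\in A_i$. As $x_1+x_2+x_3=0$, the $h_i$ cannot all vanish. By the triangle inequalities, the only case left to exclude is, up to the numbering,
$$
h_1=0,\qquad x_1\in A_1,\qquad h_2=h_3>0.
$$
Along the sequence, $w_1^\eps\le h_1\Phi^{-1}(1-\eps_0)$, and this bound tends to $0$. Thus $w_2^\eps+w_3^\eps\ge0$ at the limit. Since $h_2=h_3$, this means that $f_2^\eps+f_3^\eps\ge1$, and so
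$$
\om_{A_2}(x_2,h_2)+\om_{A_3}(x_3,h_2)>1.
$$
As $\mu$ is even, the sets $A_2-x_2$ and $x_3-A_3$ must meet. Hence $-x_1=x_2+x_3$ belongs to $A_2+A_3$, which contradicts $x_1\in A_1$. This proves that $E$ is compact.

We now choose $(\eps,z)\in E$ with $\eps$ as large as possible. Then $S_\eps\le0$ on $\D$, for at a point where $S_\eps>0$ we could increase $\eps$. In particular $S_\eps(z)=0$, and the functions $w_i=w_i^\eps$ are finite and smooth near the points $(x_i,h_i)$. By (\ref{eqw}) and (\ref{strict}),
$$
\sum_{i=1}^3(h_i^2+w_i^2)\Delta w_i>(\nu+1)\sum_{i=1}^3R(w_i).
$$
This contradicts (\ref{two}).
\end{proof}

\subsection{The equality cases}

As Shenfeld and van Handel \cite{SvH} did in the Gaussian case, we rely on a strong maximum principle. Here the classical one is enough. We use it together with Hopf's lemma, in the following form (see \cite{GT}, Lemma 3.4 and Theorem 3.5). Let $U$ be an open ball and let $\mathcal A=\sum a_{jk}\partial_j\partial_k$ be uniformly elliptic on $U$, with bounded coefficients. Let $S\in C^2(\overline U)$ satisfy $S\le0$ and $|\mathcal AS|\le C(|S|+|\nabla S|)$. If $S$ and $\nabla S$ vanish at some point of $\overline U$, then $S=0$ on $U$.

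\begin{proof}[Proof of the second part of Theorem~\ref{main}]
Let $A_1=\alpha A$, $A_2=\beta B$ and $A_3=-(\alpha A+\beta B)^c$. Since both sides of (\ref{ehrhard}) are finite, these sets and their complements have positive measure. Hence the functions $w_i=W_{A_i}$ are finite and real analytic. Their sum $S$ is non-positive on $\D$, and it vanishes at the point $z$ given by $x_i=0$ and $(h_1,h_2,h_3)=(\alpha,\beta,1)$. We regard $S$ as a function of $(x_1,x_2,h_1,h_2,h_3)$, with $x_3=-x_1-x_2$. Setting $k_i=h_i^2+w_i^2$, we have everywhere, by Proposition~\ref{pde},
\begin{equation}\label{sum}
\sum_{i=1}^3k_i\,\Delta w_i=(\nu+1)\sum_{i=1}^3R(w_i).
\end{equation}

At $z$, the three vectors $(\eta_i,w_i)\in\R^3$ add up to zero and have lengths $\sqrt{k_i}$. They are collinear exactly in the two cases excluded in the statement. We thus assume that they are not collinear, which has two consequences.

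First, $\nabla S(z)=0$. If the triangle with sides $h_i$ is not flat, this is part of Proposition~\ref{contact}. If it is flat, say $h_3=h_1+h_2$ after renumbering, then (\ref{two}) and (\ref{sum}) show that (\ref{square}) vanishes. Since $w_1/h_1\ne w_2/h_2$, we get $q=0$, as wanted.

Second, $|k_3-k_1-k_2|<2\sqrt{k_1k_2}$ at $z$. Hence the operator
$$
\mathcal A=k_1\Delta_{x_1}+k_2\Delta_{x_2}+(k_3-k_1-k_2)\,\nabla_{x_1}\!\cdot\nabla_{x_2}+\sum_{i=1}^3k_i\,\partial_{h_i}^2
$$
is uniformly elliptic near $z$. The function $\mathcal AS$ is the left-hand side of (\ref{sum}). For the right-hand side, we write
$$
\sum_{i=1}^3R(w_i)=(|\nabla w_3|^2-1)\,S+\sum_{i=1}^2w_i\,(|\nabla w_i|^2-|\nabla w_3|^2)+\sum_{i=1}^3\Big(h_i-\frac{w_i^2}{h_i}\Big)\partial_hw_i.
$$
Since $\partial_hw_i=\partial_{h_i}S$, and $\nabla_xw_i-\nabla_xw_3=\nabla_{x_i}S$ for $i=1,2$, we obtain $|\mathcal AS|\le C(|S|+|\nabla S|)$ near $z$.

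Let $U\subset\D$ be a small open ball with $z\in\overline U$. By the result recalled above, $S=0$ on $U$. So on $U$ we have $\partial_hw_1=\partial_hw_2=0$ and $\nabla_xw_1(x_1,h_1)=\nabla_xw_2(x_2,h_2)$. As the variables are independent, these two gradients are equal to a constant vector $p$. By analyticity, there are constants $b_i$ such that
$$
\om_{A_i}(x,h)=\Phi\Big(\frac{\langle p,x\rangle+b_i}h\Big),\qquad i=1,2,
$$
for all $x$ and $h$. Let $h\to0$. The indicator function of $A_i$ is not almost everywhere constant, so $p\neq0$, and $A_i=\{\langle p,x\rangle+b_i>0\}$ up to a null set.
\end{proof}

\noindent
{\bf Remark.}
The two exceptions do occur. There is equality in (\ref{ehrhard}) when $\alpha+\beta=1$ and $A=B$ is a convex body, and also when $\alpha=1+\beta$, $B$ is a convex body and $A=-B^c$.

\subsection{The case of convex sets}

Several consequences of Ehrhard's inequality now extend to Cauchy measures. The second statement below is the analogue for these measures of the concavity observed by Costa and Cover for convex sets. The third one is a sharp Gr\"unbaum inequality, whose Gaussian version is due to Fradelizi, Langharst, Liu, Mar\'in Sola and Tang \cite{FL}.

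\begin{prop}\label{convex}
Let $K\ne\R^n$ be a closed convex set with non-empty interior.
\begin{enumerate}
\item The function $W_K$ is concave on $\R^n\times(0,+\infty)$ and non-increasing in $h$. In particular, $\Phi^{-1}(\mu(tK))\ge t\,\Phi^{-1}(\mu(K))$ for $t\ge1$.
\item The function $t\mapsto\Phi^{-1}(\mu(K+tB_2^n))$ is concave on $\R_+$.
\item Let $\nu>1$ and $\mu(K)=\Phi(a)$. If a closed half-space $H$ contains the barycenter of $K$ with respect to $\mu$, then
$$
\mu(K\cap H)\ge\Phi\left(-\frac{(1+a^2)\,\Phi'(a)}{(\nu-1)\,\Phi(a)}\right).
$$
Equality is attained for half-spaces $K$.
\end{enumerate}
\end{prop}

\begin{proof}
The concavity of $W_K$ follows from (\ref{sym}) and from statement (ii) of Proposition~\ref{equiv}, applied to $(1-\la)K$ and $\la K$ with $h_3=h_1+h_2$. For the monotonicity, we take $\la=\frac12$, $h_1=h_2=h/2$ and $h_3\le h$. Then we use $\Phi^{-1}(\mu(tK))=t\,W_K(0,1/t)$. The second statement is (\ref{ehrhard}) for two parallel sets of $K$, with $\alpha+\beta=1$.

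For the third one, let $e$ be the outer normal of $H$. Let $X$ have law $\mu$ conditioned on $K$, and set $Y=\langle X,e\rangle$. By (\ref{ehrhard}), the function $\psi(s)=\Phi^{-1}(\mu(K\cap\{\langle x,e\rangle\le s\}))$ is concave where it is finite. The variable $\Phi(\psi(Y))$ is uniform on $[0,\Phi(a)]$. By Jensen's inequality,
$$
\Phi^{-1}(\mu(K\cap H))\ge\psi(\mathbb EY)\ge\mathbb E\,\psi(Y)=\frac1{\Phi(a)}\int_{-\infty}^as\,\Phi'(s)\,\de s=-\frac{(1+a^2)\,\Phi'(a)}{(\nu-1)\,\Phi(a)}.
$$
If $K=\{\langle x,e\rangle\le a\}$ and $\partial H$ contains the barycenter, both inequalities are equalities.
\end{proof}

\noindent
{\bf Remark.}
For $\nu=1$, the number $\om_A(x,h)$ is the classical harmonic measure of $A$ in the upper half-space, that is, the normalized solid angle under which $A$ is seen from $(x,h)$. In this case $W_A=-h\cot(\pi\om_A)$. Thus $h\cot(\pi\om_K)$ is a convex function of the point of view whenever $K$ is convex.

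\subsection{Measures with light tails}

One may wonder whether other radial measures, for instance log-concave ones, satisfy Ehrhard's inequality. The next theorem shows that this fails for rapidly decreasing densities, even if one considers only convex sets.

\begin{theo}\label{light}
Let $n\ge2$ and let $m$ be a rotation invariant probability measure on $\R^n$, with a continuous density $g$ such that $|x|^kg(x)$ is bounded for every $k\ge0$. Set $F(b)=m(\{x_1\le b\})$. Assume that
$$
F^{-1}(m((1-\la)K+\la K'))\ge(1-\la)F^{-1}(m(K))+\la F^{-1}(m(K'))
$$
for all $\la\in(0,1)$ and all convex sets $K,K'$ for which the three measures belong to $(0,1)$. Then $m$ is Gaussian.
\end{theo}

\begin{proof}
Let $\rho\in(0,+\infty]$ be the supremum of $|x|$ on the support of $m$. We write $x=(x_1,x')$ with $x'=(x_2,\dots,x_n)$, and we set
$$
\varphi(b)=F'(b)=\int g(b,x')\,\de x',\qquad\chi(b)=\int x_2^2\,g(b,x')\,\de x',\qquad\tau=\frac\chi\varphi.
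$$
These functions are even, continuous and positive on $(-\rho,\rho)$. Let $\zeta$ be a smooth function with compact support. By rotation invariance, the function $(x_1\partial_2-x_2\partial_1)(x_2\zeta(x_1))$ has mean zero for $m$. This means that $\chi'(b)=-b\,\varphi(b)$, that is,
\begin{equation}\label{stein}
(\log\chi)'(b)=-\frac b{\tau(b)}.
\end{equation}

For $\eps>0$, consider the convex set $K_\eps=\{x_1\le-\eps x_2^2\}$. For $r>0$, one has $be_1+rK_\eps=\{x_1\le b-\eps x_2^2/r\}$. By dominated convergence, the measure of this set is $F(b)-\eps\chi(b)/r+o(\eps)$ as $\eps\to0$. So, for $|b|<\rho$,
$$
F^{-1}(m(be_1+rK_\eps))=b-\eps\,\frac{\tau(b)}r+o(\eps).
$$
These sets depend affinely on $(b,r)$ for the Minkowski addition. The hypothesis thus implies that $(b,r)\mapsto\tau(b)/r$ is convex. Hence
$$
\sqrt{\tau(b)}=\frac12\inf_{r>0}\Big(r+\frac{\tau(b)}r\Big)
$$
is convex. Being even, it is minimal at $0$. Since $\tau(b)\le\rho^2-b^2$, this forces $\rho=+\infty$. If $\tau$ were not constant, we would have $\tau(b)\ge cb^2$ for large $b$ and some $c>0$. Then (\ref{stein}) would give $\chi(b)\ge c'b^{-1/c}$ with $c'>0$, against the decay of $g$. So $\tau$ is constant and, by (\ref{stein}), $\varphi=\chi/\tau$ is a Gaussian density. All the one-dimensional marginals of $m$ have this density, hence $m$ is Gaussian.
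\end{proof}

\noindent
{\bf Remark.}
For $\mu_{n,\nu}$ with $\nu>1$, one finds $\tau(b)=(1+b^2)/(\nu-1)$. The convexity of $\sqrt{1+b^2}$ corresponds to the triangle inequality between the numbers $\sqrt{h_i^2+w_i^2}$, on which Proposition~\ref{contact} rests.

\section{Further analogies}

We turn to the second role of the heat flow. By de Bruijn's identity, the derivative of $N(X_t)$ is proportional to $N(X_t)I(X_t)$, and Costa's theorem states that this product is non-increasing. Theorem~\ref{path} is a geometric statement of the same kind, with no assumption of convexity or connectedness. In this section $\nu=n\ge3$, and we write
$$
u=\Phi^{-1}(\om_A),\qquad J=(1+u^2)^{-\frac{n-1}2},\qquad P_A(h)=\frac1{\kappa_nh}\int_{\R^n}J(x,h)\,\de x.
$$
Up to a constant factor, $J$ is the surface area of a cap of measure $\om_A$ in $S^n$. By (\ref{Phi}),
\begin{equation}\label{J}
J\le C\min(\om_A,1-\om_A)^\frac{n-1}n,\qquad\mbox{and}\qquad J\sim c\,\om_A^\frac{n-1}n\quad\mbox{as }\om_A\to0.
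\end{equation}
Since $A$ is bounded, it follows that $J\le C(1+|x|)^{-2(n-1)}$, locally uniformly in $h$. As $n\ge3$, the function $P_A$ is finite and continuous.

\begin{proof}[Proof of Theorem~\ref{path}]
We start with the convexity. By (\ref{equ}), $Lu=\frac{(n+1)u}{1+u^2}|\nabla u|^2$. The chain rule then gives $LJ=-(n-1)J\,|\nabla u|^2/(1+u^2)$. By Proposition~\ref{balls},
$$
\delta:=h^2LJ+(n-1)J=(n-1)\,J\,\Big(1-\frac{h^2|\nabla u|^2}{1+u^2}\Big)\ge0.
$$
Moreover $\delta=0$ everywhere if $A$ is a ball up to a null set, and $\delta>0$ everywhere otherwise. Let $\zeta$ be a smooth, radially non-increasing function with compact support and $\zeta(0)=1$. We integrate $\delta$ against $\zeta(x/s)$ and let $s\to+\infty$. The term containing $\Delta_xJ$ tends to $0$ after two integrations by parts, since $J$ is integrable in $x$. Hence $\phi=hP_A$ satisfies, in the sense of distributions,
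$$
h^2\phi''-(n-1)h\phi'+(n-1)\phi=\frac1{\kappa_n}\int_{\R^n}\delta(x,h)\,\de x.
$$
The left-hand side is $h^n(h^{3-n}P_A')'$. So, as a function of $h^{n-2}$, $P_A$ is affine if $A$ is a ball and strictly convex otherwise. A convex function with a finite limit at $+\infty$ is non-increasing. Therefore the rest of the first statement will follow from the second one.

Let us compute the limit at infinity. Let $A^*=rB_2^n$ have the same volume as $A$, and let $MB_2^n$ contain both sets. The logarithm of $(h^2+|x-y|^2)^{-n}$ is $\frac nh$-Lipschitz in $y$, so
$$
\e^{-2nM/h}\le\frac{\om_A(x,h)}{\om_{A^*}(x,h)}\le\e^{2nM/h}.
$$
Both flows are at most $c_{n,n}|A|h^{-n}$. By (\ref{J}), $P_A(h)/P_{A^*}(h)$ tends to $1$. Using Proposition~\ref{balls}, the change of variables $x=h\xi$ and dominated convergence, we find
$$
\lim_{h\to+\infty}P_{A^*}(h)=\frac1{\kappa_n}\int_{\R^n}\Big(\frac{2r}{1+|\xi|^2}\Big)^{n-1}\de\xi=\frac{|\partial A^*|}{\kappa_n}\int_\R\frac{\e^s\,\de s}{(\cosh s)^{n-1}}.
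$$
The last integral is $\int_\R(\cosh s)^{2-n}\de s=\kappa_n$. The limit is thus $|\partial A^*|=n|B_2^n|^\frac1n|A|^\frac{n-1}n$.

Finally, assume that $A$ is open with $C^2$ boundary. Let $d(x)$ be the signed distance to $\partial A$, positive in $A$. We choose $r>0$ such that every point of $\partial A$ is touched by an inner and an outer ball of radius $2r$. On $\{|d|\ge r\}$ we have $\min(\om_A,1-\om_A)\le Ch^n(1+|x|)^{-2n}$. By (\ref{J}), this region contributes $O(h^{n-2})$ to $P_A(h)$. If $|d(x)|<r$, we compare $A$ with the two balls of radius $r$ tangent to $\partial A$ at the point nearest to $x$. Proposition~\ref{balls} and (\ref{sym}) give
$$
|W_A(x,h)-d(x)|\le\frac{d(x)^2+h^2}{2r}.
$$
We write $x=y+hs\,\mathbf n(y)$, where $y\in\partial A$, $\mathbf n(y)$ is the inner unit normal and $|s|<r/h$. Then $|u-s|\le h(1+s^2)/(2r)$. So $u$ tends to $s$ as $h\to0$, and $|u|\ge(|s|-1)/2$ as soon as $h\le r$. The Jacobian of $(y,s)\mapsto x$, divided by $h$, is bounded and tends to $1$. By dominated convergence,
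$$
\lim_{h\to0}P_A(h)=\frac{|\partial A|}{\kappa_n}\int_\R(1+s^2)^{-\frac{n-1}2}\,\de s=|\partial A|.\qedhere
$$
\end{proof}

\noindent
{\bf Remark.}
For a bounded open set with $C^2$ boundary, Theorem~\ref{path} refines the isoperimetric inequality into
$$
|\partial A|\ge P_A(h)\ge P_A(h')\ge n|B_2^n|^\frac1n|A|^\frac{n-1}n,\qquad0<h<h'.
$$
After division by $|A|^{\frac{n-1}n}$, this is a non-increasing path from the isoperimetric ratio of $A$ to that of the ball. It was noticed in \cite{FM} that the Costa-Cover conjecture would have produced such a path, through the parallel sets.\\

\noindent
{\bf Extensions.}\\
The measures $\gamma_n$ and $\mu_{n,1}$ are rotation invariant stable laws, of index $2$ and $1$. We do not know whether the other rotation invariant stable laws satisfy Ehrhard's inequality. Their tails are heavy, so Theorem~\ref{light} does not exclude them, but our proof depends on the equation $L\om_A=0$.

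\end{document}
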